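\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Universality of the tacnode process]
{Non-colliding Brownian motions with arbitrary boundary data and universality of the tacnode process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study non-colliding Brownian bridges whose starting points and endpoints are arbitrary in a bounded interval. We prove that if two groups of paths touch along curved parts of their boundaries, at the critical distance, then the paths near the point of contact converge to the extended tacnode process. This was known for two starting points and two endpoints. The limit is identified with a pair of independent Airy line ensembles conditioned not to meet. The main step is a formula for the boundary of a single group, and a proof that the Airy line ensemble appears wherever this boundary is curved. No regularity of the starting points or endpoints is assumed.
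\end{abstract}

\maketitle

\section{Introduction and results}\label{sect1}
\subsection{Introduction}\label{sect1.1}
A large number of non-colliding Brownian bridges fill a region of the space-time plane, and the local behaviour of the paths is expected to depend only on the local geometry of this region. The sine, Airy and Pearcey processes correspond to interior points, smooth boundary points and cusps. A fourth limit, the {\it tacnode process}, corresponds to a point where two parts of the region are tangent.

For bridges with two starting points and two endpoints, the tacnode limit was found at a single time by Delvaux, Kuijlaars and Zhang, \cite{DKZ11}. Johansson, \cite{Jo13}, obtained the extended kernel in the symmetric case, and Ferrari and Vet\H{o}, \cite{FV12}, extended his result to groups of different sizes. Delvaux, \cite{De18}, showed that the Riemann-Hilbert and Airy resolvent formulas agree. The process also appears for random walks, \cite{AFvM13}, in the double Aztec diamond, \cite{AJvM14}, and for Brownian motions on a circle, \cite{LW16}. See \cite{Xu26} for a recent list of references. Each of these limit theorems concerns special boundary conditions, for which the correlation kernel can be analyzed directly.

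For general starting points and endpoints the kernel contains the inverse of a large matrix, and even the ordinary edge is difficult. The closest result that we know is due to Huang, \cite{Hu20}. He obtains the Airy point process at a fixed time, assuming that the limit shape can be continued beyond the final time, that the final density is non-critical with connected support, and that the data approximate their limits at a nearly optimal rate.

In this paper we prove that the tacnode limit holds for arbitrary bounded data. The hypotheses only express that there is a tacnode: the two boundaries are curved at the point of contact, and their distance is of the critical order. Along the way we obtain the Airy line ensemble at the edge of one group, without any of the assumptions just listed.

The method does not use the kernel of the bridges. We start from Morozov's formula for a correlation function in the Harish-Chandra-Itzykson-Zuber (HCIZ) integral, \cite{Mo92}, in the form given by Eynard, \cite{Ey04}. We show that it computes a Feynman-Kac functional of the paths along a line, and we invert this relation to get the resolvent at a fixed time. Positivity of the correlation function then forces a square root edge. A comparison of two large deviation bounds reduces the edge to that of a deformed GUE matrix without critical outliers. The passage from one time to the whole line ensemble rests on the characterization theorem of Aggarwal and Huang, \cite{AH25}. Finally, two groups are glued together by conditioning on an event whose probability stays positive, and the kernel of the limit is read off from \cite{Jo13} and \cite{FV12}. We also use the Brownian Gibbs property of Corwin and Hammond, \cite{CH14}, the idea of Wu, \cite{Wu24}, to get regularity of the paths from log-concavity, and a tail estimate in the spirit of the tangent method, see \cite{GH22}.

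\subsection{Results}\label{sect1.2}
Fix $K>0$. Let $1\le n\le N$, and let $a_1\ge\dots\ge a_n$ and $b_1\ge\dots\ge b_n$ be points in $[-K,K]$. These data may depend on $N$ in any way. By a {\it group} we mean $n$ non-colliding Brownian bridges $X_1>\dots>X_n$ on $[0,1]$, with variance $1/N$ per unit time, such that $X_i(0)=a_i$ and $X_i(1)=b_i$. Coinciding points are understood as a limit.

Let $A=\diag(a_i)$ and $B=U\diag(b_j)U^*$, where the unitary matrix $U$ has density proportional to $e^{N\Tr AB}$ with respect to Haar measure. Set
\begin{equation}\label{F}
F(x,y)=\frac1N\,\E\Tr\,(x-A)^{-1}(y-B)^{-1}=\int\frac{d\mu(a,b)}{(x-a)(y-b)},
\end{equation}
where $\mu=N^{-1}\sum_{i,j}\E|U_{ij}|^2\delta_{(a_i,b_j)}$ is a positive measure of mass $n/N$. For $0\le t\le1$ define
\begin{equation}\label{gamma}
\gamma(t)=\inf\{(1-t)x+ty\,;\ x>a_1,\ y>b_1,\ F(x,y)\le1\}.
\end{equation}
The following lemma is proved in section \ref{sect4}. Part (a) is Morozov's formula, and it makes $\gamma$ explicit.

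\begin{lemma}\label{lemF}
{\rm (a)} If the $a_i$ are distinct and the $b_j$ are distinct, then
\begin{equation}\label{morozov}
1-F(x,y)=\frac{\det\Big(e^{Na_ib_j}\big(1-\frac1{N(x-a_i)(y-b_j)}\big)\Big)_{1\le i,j\le n}}{\det\big(e^{Na_ib_j}\big)_{1\le i,j\le n}}.
\end{equation}
{\rm (b)} We have
\begin{equation}\label{chord}
0\le\gamma(t)-(1-t)a_1-tb_1\le2\sqrt{t(1-t)}.
\end{equation}
On $(0,1)$ the function $\gamma$ is analytic, $\kappa=-\gamma''$ is positive, and $\gamma'$ decreases from $+\infty$ to $-\infty$. The infimum in \eqref{gamma} is attained at a unique point $(x(t),y(t))$, and $\ell_t(s)=(1-s)x(t)+sy(t)$ is the tangent line to $\gamma$ at $t$.
\end{lemma}

For example, if all paths start at $a$, then $F(x,y)=\frac1{N(x-a)}\sum_j\frac1{y-b_j}$. If they also end at $a$, then $\gamma(t)=a+2\sqrt{t(1-t)n/N}$. Our first result is that $\gamma$ is always the upper boundary of the group.

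\begin{theorem}\label{thmshape}
For every $\epsilon>0$ there are $c,C>0$, depending only on $\epsilon$ and $K$, such that
\[
\Prob\Big(\sup_{0\le t\le1}|X_1(t)-\gamma(t)|>\epsilon\Big)\le Ce^{-cN}.
\]
\end{theorem}

We call a sequence of times $t_N\in(0,1)$ {\it regular} if there is a $\delta>0$ such that, for all large $N$,
\begin{equation}\label{regular}
x(t_N)\ge a_1+\delta,\qquad y(t_N)\ge b_1+\delta .
\end{equation}
Thus the tangent line passes strictly above the starting points and the endpoints.

\begin{remark}\label{remreg}
Suppose that $\gamma\to\gamma_\infty$ uniformly, which always holds along a subsequence, and that $t_N\to t_*\in(0,1)$. Then $t_N$ is regular if and only if $\gamma_\infty$ is affine neither on $[0,t_*]$ nor on $[t_*,1]$. Indeed, if $x(t_N)-a_1\to0$ along a subsequence, then $\gamma_\infty$ has a supporting line at $t_*$ through $(0,\gamma_\infty(0))$, so it is affine on $[0,t_*]$. The same holds at the other end. Conversely, we show in section \ref{sect3.1} that $\gamma_\infty''(t_*)<0$ in the regular case. Some condition of this kind is needed, since finitely many paths that start and end on the tangent line already change the edge limit, \cite{AFvM10}.
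\end{remark}

Let $\mathcal P=(\mathcal P_1>\mathcal P_2>\cdots)$ be the parabolic Airy line ensemble, \cite{PS02}, \cite{CH14}. It is normalized so that its paths have variance $2$ per unit time and $(\mathcal P_i(\tau)+\tau^2)_{i\ge1}$ is the Airy point process for each $\tau$. The law of $\mathcal P_1(0)$ is the Tracy-Widom distribution $F_2$. Convergence of line ensembles means joint convergence in law of any finite number of paths, uniformly on compact sets. Set
\begin{equation}\label{scales}
T_N=\Big(\frac2{\kappa(t_N)^2N}\Big)^{1/3},\qquad S_N=\Big(\frac1{2\kappa(t_N)N^2}\Big)^{1/3}.
\end{equation}

\begin{theorem}\label{thmairy}
If $t_N$ is regular, then the paths
\[
\mathcal X_i(\tau)=S_N^{-1}(X_i-\ell_{t_N})(t_N+T_N\tau),\qquad i\ge1,
\]
converge to $\mathcal P$ as $N\to\infty$.
\end{theorem}

We turn to the tacnode. Consider $N$ non-colliding bridges with variance $1/N$ and arbitrary data in $[-K,K]$. Let $X_1^->X_2^->\cdots$ be the $n$ lowest paths and $X_1^+<X_2^+<\cdots$ the other $N-n$. Let $\gamma^-$ be the function \eqref{gamma} for the data of the lower group. Let $-\gamma^+$ be the function \eqref{gamma} for the data of the upper group, reflected in the time axis. By lemma \ref{lemF}, $\gamma^+-\gamma^-$ has a unique minimum point $t_N\in(0,1)$. Write $d_N$ for the minimal value and $\kappa^\pm=|(\gamma^\pm)''(t_N)|$. Let $\ell$ be the tangent line to $\gamma^-$ at $t_N$, and define $T_N$ and $S_N$ by \eqref{scales} with $\kappa^-$. We assume that
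\begin{itemize}
\item[(i)] $t_N$ is regular for the lower group and for the reflected upper group,
\item[(ii)] $\kappa^+/\kappa^-\to\sqrt\lambda$ and $d_N/S_N\to(1+\sqrt\lambda)\sigma$ for some $\lambda>0$, $\sigma\in\R$.
\end{itemize}
Under (i) the curvatures stay away from $0$ and $\infty$, so up to passing to subsequences (ii) just says that $d_N=O(N^{-2/3})$. Set
\begin{equation}\label{tacscale}
\mathcal X_i^\pm(\tau)=S_N^{-1}(X_i^\pm-\ell)(t_N+T_N\tau)-\sigma .
\end{equation}

We write the extended tacnode kernel as in \cite{FV12}. Let $K_{\Ai}$ be the Airy kernel, $\Ai^{(s)}(x)=e^{2s^3/3+xs}\Ai(s^2+x)$, $\tilde\sigma=\lambda^{1/6}(1+\sqrt\lambda)^{2/3}\sigma$, and
\begin{align*}
\mathcal B_{\tau,\xi}(x)&=\int_0^\infty\Ai^{(\tau)}\big(\xi+(1+\lambda^{-1/2})^{1/3}r\big)\Ai(x+r)\,dr,\\
\beta_{\tau,\xi}(x)&=\lambda^{1/6}\Ai^{(\lambda^{1/3}\tau)}\big(-\lambda^{1/6}\xi+(1+\sqrt\lambda)^{1/3}x\big).
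\end{align*}
With the operator and the inner product taken in $L^2(\tilde\sigma,\infty)$, define
\begin{align*}
&L^{\lambda,\sigma}(\tau_1,\xi_1,\tau_2,\xi_2)=\int_0^\infty\Ai^{(-\tau_1)}(\sigma+\xi_1+r)\Ai^{(\tau_2)}(\sigma+\xi_2+r)\,dr\\
&\qquad+(1+\lambda^{-1/2})^{1/3}\big\langle\mathcal B_{\tau_2,\sigma+\xi_2}-\beta_{\tau_2,\sigma+\xi_2},(I-K_{\Ai})^{-1}\mathcal B_{-\tau_1,\sigma+\xi_1}\big\rangle
\end{align*}
and
\begin{align*}
\mathcal L^{\lambda,\sigma}_{\rm tac}(\tau_1,\xi_1,\tau_2,\xi_2)={}&-\frac{e^{-(\xi_1-\xi_2)^2/4(\tau_2-\tau_1)}}{\sqrt{4\pi(\tau_2-\tau_1)}}1_{\tau_1<\tau_2}+L^{\lambda,\sigma}(\tau_1,\xi_1,\tau_2,\xi_2)\\
&+\lambda^{1/6}L^{1/\lambda,\lambda^{2/3}\sigma}(\lambda^{1/3}\tau_1,-\lambda^{1/6}\xi_1,\lambda^{1/3}\tau_2,-\lambda^{1/6}\xi_2).
\end{align*}
The case $\lambda=1$ is the symmetric tacnode of \cite{Jo13}. Our main result is

\begin{theorem}\label{thmtac}
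Assume {\rm (i)} and {\rm (ii)}, and let $\mathcal P$ and $\mathcal P'$ be independent parabolic Airy line ensembles.

{\rm (a)} The pair $(\mathcal X^-,\mathcal X^+)$ converges to the pair
\begin{equation}\label{pair}
\big(\mathcal P_i(\tau)-\sigma\big)_{i\ge1},\qquad\big(\sqrt\lambda\,\sigma-\lambda^{-1/6}\mathcal P'_j(\lambda^{1/3}\tau)\big)_{j\ge1},
\end{equation}
conditioned on the event that the first ensemble stays below the second for all $\tau\in\R$. This event has probability $F_2(\tilde\sigma)$.

{\rm (b)} For any $\tau_1,\dots,\tau_k$, the correlation function of the paths \eqref{tacscale} at $(\tau_1,\xi_1),\dots,(\tau_k,\xi_k)$ converges in $L^1_{\rm loc}(\R^k)$ to
\[
\det\big(\mathcal L^{\lambda,\sigma}_{\rm tac}(\tau_i,\xi_i,\tau_j,\xi_j)\big)_{1\le i,j\le k},
\]
and this is the correlation function of the limit in {\rm (a)}.
\end{theorem}

Theorem \ref{thmshape} is proved in section \ref{sect2}, and theorems \ref{thmairy} and \ref{thmtac} in section \ref{sect3}.

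\begin{remark}
Adding a linear function to the paths of a group adds the same function to $\gamma$. Hence any two groups can be put in the position (i), (ii) at any time that is regular for both, along a subsequence. Condition (i) implies that equally many starting points and endpoints lie below $\ell$. We do not treat the case when some paths pass from one group to the other, where a different limit is expected, compare \cite{BL19}. Also, (b) concerns correlation functions, and we make no claim about pointwise convergence of a particular kernel.
\end{remark}

\begin{remark}[Notation]
The dependence on $N$ is usually suppressed, and limits along a subsequence carry the index $\infty$. The constants $c,C>0$ do not depend on $N$. An event holds {\it with overwhelming probability} (w.o.p.) if its complement has probability at most $Ce^{-N^c}$. We write $m_i(t)=\E X_i(t)$, and $X_i=m_i=-\infty$ for $i>n$. Inequalities are proved for distinct starting points and distinct endpoints, with constants independent of the spacings, and extend to all data by continuity.
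\end{remark}

\section{The resolvent for arbitrary starting points and endpoints}\label{sect2}
\subsection{Three properties of the paths}\label{sect2.1}
We first recall some standard facts.

{\it Matrix model.} Let $H$ be an $n\times n$ GUE matrix with $\E|H_{ij}|^2=1/N$, so that $\E\|H\|\le2\sqrt{n/N}$. Let $W$ be a Hermitian Brownian bridge from $0$ to $0$, independent of $U$, such that $W(t)$ has the law of $\sqrt{t(1-t)}H$. Then the $X_i(t)$ are the eigenvalues of
\begin{equation}\label{matrix}
M(t)+W(t),\qquad M(t)=(1-t)A+tB .
\end{equation}
To see this, condition Dyson's matrix Brownian motion started at $A$ on its spectrum at time $1$, compare \cite{Gu04}. By Weyl's inequality the functions $m_i$, $i\le n$, are uniformly bounded and equicontinuous.

{\it Monotonicity.} Non-colliding bridges conditioned to stay between a floor and a ceiling are stochastically increasing in the starting points, the endpoints, the floor and the ceiling, \cite[Lemmas 2.6 and 2.7]{CH14}. Resample the top $k$ paths on a time interval and remove their floor. Without the floor their sum has an affine mean, by \eqref{matrix}. Hence $m_1+\dots+m_k$ is concave.

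{\it Concentration.} The law of $X$ is a Gaussian measure conditioned on a convex set. By Pr\'ekopa's theorem its finite dimensional marginals have log-concave densities with respect to those of free bridges, so they satisfy the same Gaussian concentration inequality, see \cite{Le01}, \cite{Wu24}. Let $\Phi$ be a continuous real functional with $|\Phi(X+h)-\Phi(X)|\le\Lambda(\sum_i\int\dot h_i^2)^{1/2}$ for all $h$ vanishing at $0$ and $1$. Polygonal approximation gives
\begin{equation}\label{conc}
\Prob(|\Phi-\E\Phi|>r)\le2e^{-Nr^2/2\Lambda^2}.
\end{equation}
In particular, if $\sum c_i^2=1$, then $Z=\sum c_i(X_i-m_i)$ has sub-Gaussian increments. By chaining, for every interval $J\subset[0,1]$,
\begin{equation}\label{chain}
\Prob\Big(\sup_{s,t\in J}|Z(t)-Z(s)|>r\Big)\le Ce^{-cNr^2/|J|},
\end{equation}
with absolute constants. Note that $Z(0)=0$.

\subsection{Formula for the resolvent}\label{sect2.2}
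Fix $\eta>0$. A line $\ell(s)=(1-s)x+sy$, with $x,y\in\mathbb C$, is called {\it admissible} if $\re\ell\ge m_1+\eta$ on $[0,1]$. Set $\tilde X_i=\min(X_i,m_1+\eta/2)$ and
\[
Y(\ell)=\frac1N\sum_{i=1}^n\int_0^1\frac{ds}{(\ell(s)-\tilde X_i(s))^2}.
\]
Constants in this subsection may depend on $\eta$. By \eqref{F},
\begin{equation}\label{Fre}
|F(x,y)|\le F(\re x,\re y)\qquad\text{if }\re x>a_1,\ \re y>b_1 .
\end{equation}

\begin{lemma}\label{lemFK}
For large $N$, uniformly over admissible lines, $|F(x,y)|\le1-c$ and
\begin{equation}\label{FK}
\log(1-F(x,y))=-\E Y(\ell)+O(N^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $p_s$ be the transition density of one Brownian motion, and set
\[
\phi_j(s,w)=1-\frac{1-s}{N(\ell(s)-w)(y-b_j)},\qquad q_j(s,w)=p_{1-s}(w,b_j)\phi_j(s,w).
\]
In the variable $r=\ell(s)-w$, the space-time generator of a bridge ending at $b_j$ is $\partial_s+\frac{y-b_j-r}{1-s}\partial_r+\frac1{2N}\partial_r^2$. Applied to $\phi_j$ it gives $\phi_j/(Nr^2)$. Thus
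\[
\Big(\partial_s+\frac1{2N}\partial_w^2\Big)q_j=\frac{q_j}{N(\ell(s)-w)^2}.
\]
The process $X$ is the Doob transform of free Brownian motions by the function $\det(p_{1-s}(w_i,b_j))$. Let $s_0$ be the first time that $X_1$ reaches $m_1+\eta/2$, with $s_0=1$ if this never happens. By It\^o's formula,
\[
D(s)\exp\Big(-\frac1N\sum_i\int_0^s\frac{ds'}{(\ell(s')-X_i(s'))^2}\Big),\qquad D(s)=\frac{\det\big(q_j(s,X_i(s))\big)}{\det\big(p_{1-s}(X_i(s),b_j)\big)},
\]
is a local martingale up to time $s_0$. Apply \eqref{morozov} and \eqref{F} with $N/(1-s)$ in place of $N$ and $X_i(s)$ in place of $a_i$. This gives $D(0)=1-F(x,y)$ and $|D(s)-1|\le2(1-s)/\eta^2$ for $s\le s_0$. Hence the martingale is bounded, and it ends at $e^{-Y}$ if $s_0=1$. Since $\Prob(s_0<1)\le Ce^{-cN}$ by \eqref{chain}, we get
\[
1-F(x,y)=\E e^{-Y}+O(e^{-cN}).
\]
We have $|Y|\le4/\eta^2$, and the real and imaginary parts of $Y$ satisfy \eqref{conc} with $\Lambda=CN^{-1/2}$. So $\E|Y-\E Y|^2=O(N^{-2})$ and $1-F=e^{-\E Y}(1+O(N^{-2}))$. For real lines this gives $F\le1-c$, and \eqref{Fre} extends the bound to complex lines. The admissible lines form a convex set, on which $\log(1-F)+\E Y$ is continuous and within $O(N^{-2})$ of $2\pi i\mathbb Z$. It is real for real lines, and \eqref{FK} follows.
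\end{proof}

We now invert \eqref{FK} by integrating over all lines through a point $(t,z)$ whose slopes have a given real part. For $0<t<1$ set
\begin{equation}\label{g}
\begin{aligned}
f(z,u)&=F(z-tu,z+(1-t)u),\\
g(t,z)&=-\frac1{2\pi}\int_\R\log\big(1-f(z,u+ir)\big)\,dr .
\end{aligned}
\end{equation}
In the integral, $u$ is any real number such that $(\re z-tu,\re z+(1-t)u)$ belongs to the convex set $\{x>a_1,\,y>b_1,\,F<1\}$. The integrand is $O(r^{-2})$, so by \eqref{Fre} and Cauchy's theorem the choice of $u$ does not matter. If $d=\re z-\gamma(t)>0$ we can take $u=\gamma'(t)$. The point is then $(x(t)+d,y(t)+d)$, where $F\le(1+cd)^{-1}$. Hence $g(t,\cdot)$ is analytic in $\re z>\gamma(t)$, real on the real axis, and locally bounded there uniformly in $N$. Let
\[
G(t,z)=\frac1N\sum_{i=1}^n\frac1{z-X_i(t)} .
\]

\begin{proposition}\label{propres}
Let $t\in[\eta,1-\eta]$ and let $u$ be real with $|u|\le1/\eta$. Then w.o.p.
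\[
|G(t,z)-g(t,z)|\le N^{-9/10}
\]
for all $|z|\le1/\eta$ such that the line $s\mapsto z+(s-t)u$ is admissible.
\end{proposition}

\begin{proof}
The lines $\ell^r(s)=z+(s-t)(u+ir)$, $r\in\R$, are all admissible. Multiply \eqref{FK} by $e^{-|r|/N}/2\pi$ and integrate. Since $|f(z,u+ir)|\le\min(1-c,C/(1+r^2))$, we obtain
\begin{equation}\label{inv1}
g(t,z)=\frac1{2\pi}\int_\R e^{-|r|/N}\E Y(\ell^r)\,dr+O\Big(\frac{\log N}N\Big).
\end{equation}
Set
\[
\Psi(s,\theta)=\frac1N\sum_i\E e^{-\theta(z+(s-t)u-\tilde X_i(s))},\qquad P_R(x)=\frac R{\pi(1+R^2x^2)}.
\]
Using $\zeta^{-2}=\int_0^\infty\theta e^{-\theta\zeta}d\theta$ for $\re\zeta>0$, the main term in \eqref{inv1} becomes
\begin{equation}\label{inv2}
\int_0^\infty d\theta\int_0^1P_{N\theta}(s-t)\Psi(s,\theta)\,ds .
\end{equation}
Clearly $|\Psi|\le e^{-\theta\eta/2}$. Realize $X(s)$ and $X(t)$ as the spectra of $M(s)+\sqrt{s(1-s)}H$ and $M(t)+\sqrt{t(1-t)}H$ with the same $U$ and $H$. Weyl's inequality gives $\E|X_i(s)-X_i(t)|\le C|s-t|$ in this coupling, and therefore
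\[
|\Psi(s,\theta)-\Psi(t,\theta)|\le C\theta e^{-\theta\eta/2}|s-t|.
\]
The probability density $P_R(\cdot-t)$ has mass at most $\min(1,C/R)$ outside $[0,1]$, and $\int_0^1P_R(s-t)|s-t|\,ds\le C\log(2+R)/R$. So, up to $O(\log N/N)$, \eqref{inv2} equals
\[
\int_0^\infty\Psi(t,\theta)\,d\theta=\E\,\frac1N\sum_i\frac1{z-\tilde X_i(t)} .
\]
The last sum satisfies \eqref{conc} with $\Lambda=CN^{-1/2}$, and it equals $G(t,z)$ w.o.p. This proves the estimate for fixed $z$. Both the sum and $g$ are Lipschitz in $z$, so a union bound over a net completes the proof.
\end{proof}

\subsection{Proof of theorem \ref{thmshape}}\label{sect2.3}
By \eqref{chain} it is enough to show that $\sup|m_1-\gamma|\to0$ for every sequence of data. The functions $\gamma$ are concave and satisfy \eqref{chord}, so they are equicontinuous. Passing to a subsequence, we may assume that $\mu\to\mu_\infty$ weakly and that $\gamma\to\gamma_\infty$ and $m_1\to m_\infty$ uniformly. Both limits are concave.

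If a line lies strictly above $m_\infty$, it is admissible for some $\eta$ and all large $N$. Then $F(x,y)<1$ by lemma \ref{lemFK}, so the line lies above $\gamma$. Hence $\gamma_\infty\le m_\infty$.

For the converse, fix $t\in(0,1)$. For large $\re z$ the functions $g(t,z)$ converge, by dominated convergence in \eqref{g} with $u=0$. By Vitali's theorem they converge to an analytic function $g_\infty(t,z)$ in $\re z>\gamma_\infty(t)$. The points $X_i(t)$ lie in a fixed compact set w.o.p., and proposition \ref{propres} applies to large real $z$. It follows that
\begin{equation}\label{rho}
\frac1N\sum_i\delta_{X_i(t)}\to\rho_t
\end{equation}
in probability, where $\rho_t$ is a compactly supported measure with Stieltjes transform $g_\infty(t,\cdot)$. This function is analytic and real on $(\gamma_\infty(t),\infty)$, so $\rho_t$ has no mass there.

Let $\ell\ge\gamma_\infty$ be a line, let $\eta>0$, and put $k=\lceil\eta^2N/4\rceil$. By \eqref{rho} and \eqref{chain}, $\limsup m_k(t)\le\ell(t)$ for each $t$. By equicontinuity and \eqref{chain} again, $X_k\le\ell+\eta$ on $[0,1]$ with probability tending to $1$. Condition on such an $X_k$. The paths above it are dominated by at most $k-1$ non-colliding bridges from $\ell(0)+2\eta$ to $\ell(1)+2\eta$, conditioned to stay above $\ell+\eta$. Without this last conditioning they are the eigenvalues of $\ell+2\eta+W$, where $W$ has size less than $k$ and hence $\E\|W(t)\|\le\eta/2$. By \eqref{chain} they stay within $\eta$ of $\ell+2\eta$ with probability tending to $1$. Thus the conditioning is negligible, and $m_\infty\le\ell+3\eta$. Since $\eta$ and $\ell$ are arbitrary, $m_\infty\le\gamma_\infty$. \qed

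\section{Asymptotics and the tacnode process}\label{sect3}
\subsection{The square root}\label{sect3.1}
Let $t_N$ be regular. Since $F=1$ at $(x(t_N),y(t_N))$, we have $(x(t_N)-a_1)(y(t_N)-b_1)\le1$, so this point stays bounded. Also $n/N\ge\delta^2$. At this point $t_N/(1-t_N)=F_y/F_x$, so $t_N$ stays away from $0$ and $1$.

It suffices to prove our limit statements along a subsequence of any given subsequence. We may therefore assume that $\mu$ and $\gamma$ converge as in section \ref{sect2.3}, that $t_N\to t_*\in(0,1)$, and that $(x(t_N),y(t_N))$ converges. In a complex neighbourhood of its limit, $F$ converges uniformly to the function \eqref{F} of $\mu_\infty\ne0$. The implicit function argument in the proof of lemma \ref{lemF}(b) applies to the limit as well. Hence $\gamma\to\gamma_\infty$ with all derivatives near $t_*$, and $\kappa_*=-\gamma_\infty''(t_*)>0$. In particular, every sequence of times in a small neighbourhood of $t_*$ is regular. Write $\gamma_*=\gamma_\infty(t_*)$.

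\begin{lemma}\label{lemsqrt}
There is an $r_1>0$ such that, for large $N$, the function $\hat g(\zeta)=g(t_N,\gamma(t_N)+\zeta^2)$ extends analytically from $|\arg\zeta|<\pi/4$ to the disc $|\zeta|<r_1$. It converges uniformly there to a function $\hat g_\infty$ with $\hat g_\infty'(0)=-\sqrt{2\kappa_*}$.
\end{lemma}

\begin{proof}
Take $t=t_N$ in \eqref{g}, and let $z_0=\gamma(t_N)$, $u_0=\gamma'(t_N)$. At $(z_0,u_0)$ we have $f=1$, $f_u=0$ and $f_{uu}=-f_z/\kappa(t_N)>0$, see \eqref{curv}. By the Weierstrass preparation theorem,
\[
1-f(z,u)=(u_+(z)-u)(u-u_-(z))e^{k(z,u)}
\]
near $(z_0,u_0)$, where $k$ is analytic. The discriminant has a simple zero at $z_0$, so
\[
u_\pm(z_0+\zeta^2)=u_0\pm\sqrt{2\kappa(t_N)}\,\zeta+O(\zeta^2)
\]
are analytic in $\zeta$ and are exchanged by $\zeta\mapsto-\zeta$. Since $f$ converges uniformly to a function with the same properties, these statements hold in neighbourhoods of fixed size, and all the functions converge.

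Take $u=u_0$ in \eqref{g} and fix a small $r_0>0$. By \eqref{F} and \eqref{regular}, $|f(z_0,u_0+ir)|\le1-c$ for $|r|\ge r_0$. So this part of the integral is analytic in $z$ near $z_0$, and so is the contribution of $k$ from $|r|<r_0$. For small $\zeta>0$ the numbers $c_\pm=\pm(u_\pm-u_0)$ are positive, and
\[
\int_{-r_0}^{r_0}\log(c_\pm\mp ir)\,dr=\pi c_\pm+\chi(c_\pm),
\]
where $\chi(x)=r_0\log(r_0^2+x^2)-2r_0-2x\arctan(x/r_0)$ is even and analytic near $0$. Therefore $\hat g(\zeta)$ equals $-\frac12(u_+-u_-)$ plus an even analytic function of $\zeta$, and both terms converge.
\end{proof}

Apply the lemma to a constant sequence $t$ near $t_*$. It shows that $g_\infty(t,\cdot)$ is singular at $\gamma_\infty(t)$, so this point lies in the support of $\rho_t$. By \eqref{rho}, theorem \ref{thmshape}, \eqref{chain} and equicontinuity, we conclude that for each fixed $k$,
\begin{equation}\label{mk}
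m_k\to\gamma_\infty\quad\text{uniformly in a neighbourhood of }t_*,
\end{equation}
where the neighbourhood does not depend on $k$.

\subsection{The edge at a single time}\label{sect3.2}
Write $M=M(t_N)$ and $v=t_N(1-t_N)\to v_*$. The points $X_i(t_N)$ are the eigenvalues of $M+\sqrt vH$, with $H$ independent of $M$. Let $\nu_1\ge\dots\ge\nu_n$ be the eigenvalues of $M$, and set
\[
G_M(w)=\frac1N\sum_j\frac1{w-\nu_j},\qquad\Theta(w)=w+vG_M(w).
\]
We need two lemmas, which are proved in section \ref{sect4}. The first is a version of the known edge limit for the deformed GUE, compare \cite{Sh11}, \cite{CP16}.

\begin{lemma}\label{lemgue}
Let $M$ be deterministic and $c\le v\le1$. Suppose that $\Theta'(\omega)=0$ at a real point $\omega$ with $c\le\omega-\nu_j\le1/c$ for all $j$. Subtract $\Theta(\omega)$ from the eigenvalues of $M+\sqrt vH$ and divide by $S=(v^2\Theta''(\omega)/2)^{1/3}N^{-2/3}$. Then, for each $k$, the $k$ largest points converge in law to those of the Airy point process. The number of points above a fixed level has bounded moments of all orders. Both statements are uniform in $M$.
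\end{lemma}

\begin{lemma}\label{lemtail}
For all sufficiently small $d>0$,
\[
\limsup_{N\to\infty}\frac1N\log\Prob\big(X_1(t_N)\ge\gamma_*+d\big)\le-\sqrt{2\kappa_*}\,d^{3/2}.
\]
\end{lemma}

The critical point of $\Theta$ will turn out to be close to $\omega_*=\gamma_*-v_*\hat g_\infty(0)$. To use lemma \ref{lemgue} we must exclude that even one eigenvalue of $M$ comes near $\omega_*$. Such an eigenvalue would make the upper tail of $X_1(t_N)$ heavier than lemma \ref{lemtail} allows.

\begin{lemma}\label{lemgap}
There is a $d>0$ such that $\nu_1\le\omega_*-d$ w.o.p.
\end{lemma}

\begin{proof}
Given $M$, the density of $X(t_N)$ on $x_1>\dots>x_n$ is proportional to $\prod_{i<j}(x_i-x_j)\det(p_v(\nu_i,x_j))$, see \cite{Jo01}. The quotient $\det(p_v(\nu_i,x_j))/\prod_ip_v(\nu_i,x_i)$ is the probability that independent bridges from $\nu_i$ to $x_i$ do not collide, so it increases with $x_1$. Replacing $x_1$ by $x_1+d$ therefore multiplies the density by at least
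\begin{equation}\label{ratio}
\prod_{j\ge2}\Big(1+\frac d{x_1-x_j}\Big)\exp\Big(-\frac Nv\Big(d(x_1-\nu_1)+\frac{d^2}2\Big)\Big).
\end{equation}
By continuity this also holds when some $\nu_i$ coincide.

For $0<\epsilon<d$, let $\mathcal E$ be the event that $\nu_1>\omega_*-d$, that $|X_1(t_N)-\gamma_*|\le\epsilon$, and that $|G(t_N,z)-g_\infty(t_*,z)|\le\epsilon$ for $z\in[\gamma_*+2\epsilon,\gamma_*+2\epsilon+d]$. The last two conditions hold w.o.p. This follows from theorem \ref{thmshape}, which makes the lines above $\ell_{t_N}$ admissible, and proposition \ref{propres}. On $\mathcal E$,
\[
\frac1N\sum_{j\ge2}\log\Big(1+\frac d{x_1-x_j}\Big)\ge\int_0^dG(t_N,\gamma_*+2\epsilon+s)\,ds-o(1).
\]
By lemma \ref{lemsqrt}, $g_\infty(t_*,\gamma_*+s)=(\gamma_*-\omega_*)/v_*-\sqrt{2\kappa_*s}+O(s)$. So on $\mathcal E$ the logarithm of \eqref{ratio}, divided by $N$, is at least
\[
-\tfrac23\sqrt{2\kappa_*}\,d^{3/2}-O(d^2+\sqrt\epsilon)-o(1).
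\]
Choosing first $d$ and then $\epsilon$ small, we get
\[
\Prob\big(X_1(t_N)\ge\gamma_*+d-\epsilon\big)\ge\Prob(\mathcal E)\exp\big(-\tfrac56N\sqrt{2\kappa_*}\,d^{3/2}\big)
\]
for large $N$. For small $\epsilon$, lemma \ref{lemtail} now gives $\Prob(\mathcal E)\le e^{-cN}$.
\end{proof}

\begin{proposition}\label{propone}
If $t_N$ is regular, then for each $k$ the first $k$ of the points $S_N^{-1}(X_i(t_N)-\gamma(t_N))$ converge in law to those of the Airy point process. The number of these points above a fixed level has bounded moments of all orders.
\end{proposition}

\begin{proof}
Let $\im z\ge c$, $R=(z-M-\sqrt vH)^{-1}$, $G=G(t_N,z)=N^{-1}\Tr R$, and let $\E_H$ be the expectation given $M$. Gaussian integration by parts gives
\[
(z-v\E_HG-M)\,\E_HR=I+v\,\E_H\big[(G-\E_HG)R\big].
\]
By Gaussian concentration, $\E_H|G-\E_HG|\le C/N$, and $|G-\E_HG|\le N^{-9/10}$ w.o.p. Since $\im(z-v\E_HG)\ge c$, it follows that w.o.p.
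\begin{equation}\label{subord}
G_M(z-vG)=G+O(N^{-9/10}),
\end{equation}
uniformly for $z$ in compact subsets of the upper half plane.

Set $w(\zeta)=\gamma(t_N)+\zeta^2-v\hat g(\zeta)$. Then $w(0)\to\omega_*$ and $w'(0)\to v_*\sqrt{2\kappa_*}>0$. Decrease $r_1$ so that $|w(\zeta)-\omega_*|<d/2$ for $|\zeta|<r_1$, with $d$ from lemma \ref{lemgap}. Then w.o.p. the function
\[
\mathcal R(\zeta)=\Theta(w(\zeta))-\gamma(t_N)-\zeta^2=v\big(G_M(w(\zeta))-\hat g(\zeta)\big)
\]
is analytic and bounded by $C$ in this disc. Consider the segment $\Sigma=\{re^{i\pi/8}\,;\,r_2\le r\le r_1/2\}$. For $\zeta\in\Sigma$ the point $z=\gamma(t_N)+\zeta^2$ has $\im z\ge c$ and $\re z\ge\gamma(t_N)+c$. By theorem \ref{thmshape}, proposition \ref{propres} and \eqref{subord}, $\mathcal R=O(N^{-9/10})$ on $\Sigma$ w.o.p. By Beurling's estimate we can fix $r_2>0$ so small that $\Sigma$ has harmonic measure at least $5/6$ in the slit disc, seen from any point with $|\zeta|\le r_2$. The two constants theorem then gives
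\begin{equation}\label{remainder}
\mathcal R(\zeta)=O(N^{-3/4}),\qquad|\zeta|\le r_2 .
\end{equation}
By Cauchy's estimates and Rouch\'e's theorem, $\zeta^2+\mathcal R(\zeta)$ has a unique critical point $\zeta_0$ near $0$. It is real by symmetry, and $\zeta_0=O(N^{-3/4})$. At $\omega=w(\zeta_0)$ we obtain
\[
\Theta'(\omega)=0,\qquad\Theta(\omega)=\gamma(t_N)+O(N^{-3/4}),\qquad\Theta''(\omega)=\frac{2+o(1)}{w'(\zeta_0)^2}\to\frac1{v_*^2\kappa_*}.
\]
Thus $S/S_N\to1$ and $\Theta(\omega)-\gamma(t_N)=o(S_N)$. The event that $\nu_1\le\omega_*-d$ and \eqref{remainder} holds depends only on $M$, and on it we can apply lemma \ref{lemgue} conditionally. Its complement does not affect the moments, because there are at most $N$ points.
\end{proof}

\subsection{The line ensembles}\label{sect3.3}
We use the following two results. The first is the main theorem of \cite{AH25}, rescaled to variance $2$. Let $\mathcal Y=(\mathcal Y_1>\mathcal Y_2>\cdots)$ be a line ensemble on $\R$ with the Brownian Gibbs property. Suppose that for each $\epsilon>0$ there is a $C$ such that
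\begin{equation}\label{AH}
\Prob\big(|\mathcal Y_1(\tau)+\tau^2|\le\epsilon\tau^2+C\big)\ge1-\epsilon\qquad\text{for all }\tau .
\end{equation}
Then $\mathcal Y$ has the law of $(\mathcal P_i(\tau)+\mathfrak l\tau+\mathfrak c)_{i\ge1}$, where the random pair $(\mathfrak l,\mathfrak c)$ is independent of $\mathcal P$. The second is \cite[Proposition 2]{CS10}. If log-concave densities on $\R^k$ converge weakly to a density, then they converge in $L^1$, and their moments converge.

\begin{proof}[Proof of theorem \ref{thmairy}]
By \eqref{scales}, $T_N=2NS_N^2$ and $\kappa(t_N)T_N^2=2S_N$. So the $\mathcal X_i$ have variance $2$ per unit time, and
\[
S_N^{-1}(\gamma-\ell_{t_N})(t_N+T_N\tau)\to-\tau^2 .
\]
The times $t_N+T_N\tau$ are regular. By proposition \ref{propone}, $(\mathcal X_i(\tau))_{i\le k}$ converges in law to $(\mathcal P_i(\tau))_{i\le k}$ for each fixed $\tau$ and $k$. These laws are log-concave, so the means converge. Since $\sum_{i\le k}\E\mathcal X_i$ is concave, each $\E\mathcal X_i$ converges locally uniformly. For $Z=\mathcal X_i-\E\mathcal X_i$, \eqref{chain} becomes
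\begin{equation}\label{chain2}
\Prob\Big(\sup_{\tau,\tau'\in J}|Z(\tau)-Z(\tau')|>r\Big)\le Ce^{-cr^2/|J|},
\end{equation}
for any interval $J$ in the domain of $\mathcal X$. Hence $\mathcal X$ is tight.

Let $\mathcal Y$ be a limit point. Fix $k$ and a compact interval. The law of $k$ non-colliding bridges above a floor depends continuously on the boundary values and the floor, provided that these are strictly ordered at the two ends of the interval. This is because the avoidance event then has positive probability, and free bridges almost surely do not touch each other or the floor without crossing. At a fixed time the points $\mathcal Y_i$ are almost surely distinct. So the resampling property of the top $k$ paths passes from $\mathcal X$ to $\mathcal Y$. Since $k$ and the interval are arbitrary, $\mathcal Y$ is non-intersecting and has the Brownian Gibbs property.

For every $\tau$ the variable $\mathcal Y_1(\tau)+\tau^2$ has law $F_2$, so \eqref{AH} holds. Moreover, adding the independent variable $\mathfrak l\tau+\mathfrak c$ to $\mathcal P_1(\tau)$ does not change its law. The characteristic function of $\mathfrak l\tau+\mathfrak c$ is therefore $1$ near the origin. Thus $\mathfrak l=\mathfrak c=0$, and $\mathcal Y$ has the law of $\mathcal P$.
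\end{proof}

\begin{proof}[Proof of theorem \ref{thmtac}]
(a) Let $\Prob_0$ be the law under which the two groups are independent. By (i) and (ii), their starting points and their endpoints are strictly separated for large $N$. The law of the $N$ bridges is $\Prob_0$ conditioned on $\{\sup D<0\}$, where $D=\mathcal X_1^--\mathcal X_1^+$ and the supremum is over the whole rescaled time interval.

The tangent line to $\gamma^+$ at $t_N$ is $\ell+d_N$. The scales \eqref{scales} of the upper group are asymptotic to $\lambda^{-1/3}T_N$ and $\lambda^{-1/6}S_N$. By theorem \ref{thmairy}, under $\Prob_0$ the pair $(\mathcal X^-,\mathcal X^+)$ converges to the unconditioned pair \eqref{pair}. Let $D_\infty$ be the corresponding limit of $D$.

We must exclude collisions far from $t_N$. The function $\E_0D$ is concave, and it converges pointwise to a constant minus $(1+\sqrt\lambda)\tau^2$. Hence, for large $N$, $\E_0D(\tau)\le C-|\tau|$ on the whole time interval. Let $Z=D-\E_0D$. The variables $Z(0)$ are tight, and by \eqref{chain2},
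\[
\Prob_0\Big(\sup_{|\tau|\le j+1}|Z(\tau)-Z(0)|>j/2\Big)\le Ce^{-cj}.
\]
Summing over $j\ge R$ gives, for every $x$,
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\Prob_0\Big(\sup_{|\tau|\ge R}D(\tau)>x\Big)=0 ,
\]
and the same bound holds for $D_\infty$. Therefore $\sup D$ converges in law to $\sup D_\infty$, jointly with the two ensembles.

By the metric composition law of the directed landscape, \cite{DOV22}, for $s>0$,
\[
\sup_\tau\big(\mathcal P_1(\tau)+s^{1/3}\mathcal P_1'(s^{-2/3}\tau)\big)\ \overset{d}{=}\ (1+s)^{1/3}\mathcal P_1(0).
\]
Take $s=\lambda^{-1/2}$. We see that $\sup D_\infty$ has a continuous distribution, and that
\[
\Prob(\sup D_\infty<0)=F_2\big((1+\lambda^{-1/2})^{-1/3}(1+\sqrt\lambda)\sigma\big)=F_2(\tilde\sigma)>0 .
\]
So the conditioned laws converge, which proves (a).

(b) The correlation function is a sum, over the labels of the paths, of joint densities of $k$ distinct variables $\mathcal X^\pm_{i_j}(\tau_j)$. Each of these densities is log-concave. By (a) it converges weakly to a law that has a density, so it converges in $L^1$.

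To control large labels, fix $R$. Let $\mathcal N$ be the number of lower paths above $-R$ plus the number of upper paths below $R$, summed over the times $\tau_1,\dots,\tau_k$. The terms with some label larger than $i_0$ have total integral over $[-R,R]^k$ at most
\[
\E[\mathcal N^k;\,\mathcal N>i_0]\le\E\mathcal N^{k+1}/i_0 .
\]
The moments of $\mathcal N$ are bounded under $\Prob_0$ by proposition \ref{propone}. They remain bounded after conditioning, since $\Prob_0(\sup D<0)\to F_2(\tilde\sigma)>0$. Hence the correlation functions converge in $L^1_{\rm loc}$ to those of the limit in (a), which depend only on $\lambda$ and $\sigma$.

It remains to compute them in one example. Take standard Brownian bridges, $n$ of which start and end at $-(\sqrt n+\frac\sigma2n^{-1/6})$, while $\lfloor\lambda n\rfloor$ start and end at $\sqrt\lambda(\sqrt n+\frac\sigma2n^{-1/6})$. Use the time $\frac12(1+\tau n^{-1/3})$ and the position $\frac12\xi n^{-1/6}$. By \cite[Theorem 1.1 and its proof]{FV12}, and by \cite{Jo13} for $\lambda=1$, a correlation kernel of this system converges pointwise to $\mathcal L^{\lambda,\sigma}_{\rm tac}$. After dividing space by $\sqrt N$, $N=n+\lfloor\lambda n\rfloor$, this is a case of our setting. The example after lemma \ref{lemF} gives $t_N=1/2$, $\kappa^-=4\sqrt{n/N}$, $T_N=\frac12n^{-1/3}$, $S_N=\frac12n^{-1/6}N^{-1/2}$ and $\ell\equiv-\sigma S_N$. Conditions (i) and (ii) hold, and \eqref{tacscale} is exactly the scaling just described. The pointwise limit and the $L^1_{\rm loc}$ limit agree almost everywhere, and (b) follows.
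\end{proof}

\section{Auxiliary results}\label{sect4}
It remains to prove lemmas \ref{lemF}, \ref{lemgue} and \ref{lemtail}.

\begin{proof}[Proof of lemma \ref{lemF}]
(a) Both sides are rational in $x$ and $y$, so we may take $x>a_1$ and $y>b_1$. Replace $a_i$ by $\sqrt N(x-a_i)$ and $b_j$ by $\sqrt N(y-b_j)$. The weight of $U$ becomes $e^{\Tr AB}$, and we have to show that, for $A,B>0$,
\begin{equation}\label{mor2}
\frac{\det\big((1-\frac1{a_ib_j})e^{a_ib_j}\big)}{\det(e^{a_ib_j})}=1-\E\Tr A^{-1}B^{-1}.
\end{equation}
Let $\Delta$ be the Vandermonde determinant. For a Hermitian matrix $Q$ with eigenvalues $q_j$, the HCIZ formula, \cite{IZ80}, states that
\[
\mathcal I(a,Q):=\Delta(a)\int e^{\Tr AUQU^*}dU=c_n\frac{\det(e^{a_iq_j})}{\Delta(q)} .
\]
Thus the operator $\partial=\partial_{a_1}\cdots\partial_{a_n}$ multiplies $\mathcal I(a,Q)$ by $\det Q$. With $Q=\diag(b_j)$, a Gaussian integration gives
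\[
\frac{\mathcal I(a,Q)}{\det A}=\pi^{-n}\int_{\mathbb C^n}\mathcal I(a,Q-\xi\xi^*)\,d\xi .
\]
Apply $\partial$ to both sides. On the left use $\partial_a(a^{-1}e^{ab})=\frac ba(1-\frac1{ab})e^{ab}$. On the right use $\det(Q-\xi\xi^*)=(1-\xi^*Q^{-1}\xi)\det Q$ and integrate over $\xi$. After cancelling $\det Q/\det A$ we get
\[
\frac{c_n}{\Delta(b)}\det\Big(\Big(1-\frac1{a_ib_j}\Big)e^{a_ib_j}\Big)=\Delta(a)\int(1-\Tr A^{-1}B^{-1})e^{\Tr AB}dU .
\]
Dividing by $\mathcal I(a,Q)$ gives \eqref{mor2}.

(b) In the quadrant $x>a_1$, $y>b_1$, the integrand in \eqref{F} has negative partial derivatives and a positive definite Hessian, and hence so has $F$. The marginals of $\mu$ have atoms at $a_1$ and $b_1$, so $F$ blows up at the boundary of the quadrant. Also $F\le((x-a_1)(y-b_1))^{-1}$, which gives \eqref{chord}. For $0<t<1$ the infimum is therefore attained at a unique point. With $f$ as in \eqref{g}, and writing this point as $(z-tu,z+(1-t)u)$, it is characterized by the equations $f=1$, $f_u=0$. Their Jacobian in $(z,u)$ is $f_zf_{uu}\ne0$, so the solution is analytic in $t$, and $z=\gamma(t)$. We have $f_t=-uf_z$. Differentiating the two equations in $t$ gives
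\begin{equation}\label{curv}
\gamma'(t)=u=y(t)-x(t),\qquad\gamma''(t)=f_z/f_{uu}<0 .
\end{equation}
As $t\to0$, \eqref{chord} gives $x(t)\to a_1$, which forces $y(t)\to\infty$. So $\gamma'(t)\to+\infty$, and similarly $\gamma'(t)\to-\infty$ as $t\to1$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lemgue}]
The eigenvalues form a determinantal process with kernel, \cite{BH97}, \cite{Jo01},
\[
\frac N{(2\pi i)^2v}\oint dz\int dw\,\frac{e^{N((w-x')^2-(z-x)^2)/2v}}{w-z}\prod_j\frac{w-\nu_j}{z-\nu_j},
\]
where $z$ encircles the $\nu_j$ and $w$ runs over a vertical line to the right. Put $d_j=\omega-\nu_j$ and $\epsilon=(\sum_jd_j^{-3})^{-1/3}$, so that $S=v/(N\epsilon)$. The equation $\Theta'(\omega)=0$ reads $\sum_jd_j^{-2}=N/v$. It implies $n\ge cN$, so $\epsilon$ is of order $N^{-1/3}$. Substitute $x=\Theta(\omega)+S\xi$, $x'=\Theta(\omega)+S\xi'$, and replace $w,z$ by $\omega+\epsilon w$, $\omega+\epsilon z$. Up to a conjugation, the rescaled kernel is
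\begin{equation}\label{kernel}
\frac1{(2\pi i)^2}\iint\frac{e^{\Psi(w)-\Psi(z)-w\xi'+z\xi}}{w-z}\,dw\,dz,\qquad\Psi(w)=\sum_j\psi\Big(\frac{\epsilon w}{d_j}\Big),
\end{equation}
where $\psi(s)=\log(1+s)-s+s^2/2$. Clearly $\Psi(w)\to w^3/3$ locally uniformly.

Deform the $w$-contour to the rays $\arg w=\pm\pi/3$, $|w|\ge1$, joined along the unit circle through $1$. Deform the $z$-contour to the rays $\arg z=\pm4\pi/5$, $|z|\ge1$, joined through $-1$. The Gaussian factors allow this. We have
\[
\frac d{dr}\re\psi(re^{i\vartheta})=r^2\,\frac{\cos3\vartheta+r\cos2\vartheta}{|1+re^{i\vartheta}|^2}.
\]
Both cosines are negative for $\vartheta=\pm\pi/3$ and positive for $\vartheta=\pm4\pi/5$. So $|\re\psi|\ge c\min(r^2,r^3)$ on these rays, with the corresponding signs. Summing over $j$ gives $\re\Psi(w)\le-c|w|^2$ and $\re\Psi(z)\ge c|z|^2$ on the rays. By dominated convergence, \eqref{kernel} tends to $K_{\Ai}(\xi,\xi')$, and it is bounded by $Ce^{-(\xi+\xi')/2}$ for $\xi,\xi'$ bounded below. By Hadamard's inequality, the joint generating functions of the numbers of points in intervals bounded below converge to those of the Airy point process, and all their moments are bounded.
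\end{proof}

\begin{proof}[Proof of lemma \ref{lemtail}]
Let $\kappa'=\frac9{16}\kappa_*$. Choose a closed interval $I$ centred at $t_*$ on which \eqref{mk} holds and $-\gamma_\infty''\ge\kappa'$. Let $\bar\gamma$ equal $\gamma_\infty$ on $I$ and continue it by its tangent lines outside $I$. Then $\bar\gamma\ge\gamma_\infty$, and $\bar\kappa=-\bar\gamma''$ is bounded, nonnegative and supported in $I$. Let $d$ be so small that, with $s=\sqrt{2d/\kappa'}$, the interval $J=[t_N-s,t_N+s]$ lies in $I$ for large $N$. Fix $\epsilon>0$.

Let $\hat X$ be the top path of the group with data $(a_i,b_i)_{i\ge2}$. Let $V$ be an independent Brownian bridge from $\bar\gamma(0)+2\epsilon$ to $\bar\gamma(1)+2\epsilon$, with variance $1/N$. Raising $a_1$ and $b_1$ to these two values, monotonicity gives
\begin{equation}\label{quot}
\Prob\big(X_1(t_N)\ge\gamma_*+d\big)\le\frac{\Prob(V>\hat X,\ V(t_N)\ge\gamma_*+d)}{\Prob(V>\hat X)} .
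\end{equation}
Again by monotonicity, $\hat X$ lies stochastically between $X_2$ and $X_1$. By theorem \ref{thmshape}, $\hat X\le\bar\gamma+\epsilon$ with probability tending to $1$. Since $X_2\ge k^{-1}(X_2+\dots+X_{k+1})$, \eqref{mk} and \eqref{chain} give
\begin{equation}\label{super}
\Prob\Big(\inf_I(\hat X-\gamma_\infty)<-\epsilon\Big)\le Ce^{-cNk\epsilon^2}
\end{equation}
for every fixed $k$ and large $N$, where $c$ does not depend on $k$.

Put $\phi=V-\bar\gamma-2\epsilon$, and let $Q$ be the law of a bridge from $0$ to $0$ with variance $1/N$. By the Cameron-Martin formula, the law of $\phi$ has density $c_N\exp(-N\int\bar\kappa\phi)$ with respect to $Q$, where $c_N\ge e^{-CN}$. Restricting to $\sup|\phi|<\epsilon$ shows that the denominator in \eqref{quot} is at least $c_Ne^{-CN\epsilon}$ for large $N$. Taking $k$ large, we can therefore discard the event in \eqref{super} from the numerator. What remains of the event in the numerator implies that $\phi\ge-3\epsilon$ on $I$ and $\phi(t_N)\ge d-3\epsilon$. In particular $\int\bar\kappa\phi\ge\kappa'\int_J\phi-C\epsilon$. By the exponential Chebyshev inequality, this part of the numerator is at most
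\[
c_Ne^{CN\epsilon-2N\kappa'sd}\;\E_Q\exp\Big(N\kappa'\Big(2s\phi(t_N)-\int_J\phi\Big)\Big).
\]
The exponent in the expectation is $N\int h'\,d\phi$, where $h(t)=\frac{\kappa'}2(s-|t-t_N|)_+^2$. So the expectation equals $\exp(\frac N2\int h'^2)=\exp(N\kappa'^2s^3/3)$. Finally,
\[
2\kappa'sd-\tfrac13\kappa'^2s^3=\tfrac43\sqrt{2\kappa'}\,d^{3/2}=\sqrt{2\kappa_*}\,d^{3/2},
\]
and letting $\epsilon\to0$ proves the lemma.
\end{proof}

\end{document}
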